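# Local well-posedness of the Boltzmann equation above the Hölder exponent 2s, for all potentials and with vacuum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the inhomogeneous non-cutoff Boltzmann equation in the whole space is locally well posed for every $\gamma>-3$ and $s\in(0,1)$. The data are nonnegative, of any size, polynomially decaying in velocity, and Hölder continuous of any order $\alpha>2s$. No lower bound on the density and no behaviour at spatial infinity is assumed. For $\alpha<2s$, well-posedness with Lipschitz dependence on the data fails. We also construct weak solutions for bounded measurable data, and prove their uniqueness for cutoff kernels.

## 1. Introduction

We study
$$\mathcal Tf:=(\partial_t+v\cdot\nabla_x)f=Q(f,f),\qquad f(0)=f_0\ge0,\qquad (x,v)\in\mathbb R^3\times\mathbb R^3,\tag{1.1}$$
where
$$Q(g,u)=\int_{\mathbb R^3}\int_{\mathbb S^2}|v-v_*|^\gamma b(\cos\theta)\,\big(g(v_*')u(v')-g(v_*)u(v)\big)\,d\sigma\,dv_*.$$
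Here $v',v'_*=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma$, and $\theta\in(0,\pi/2]$ is the angle between $\sigma$ and $v-v_*$. The angular integral is a principal value at $\theta=0$. Throughout,
$$\gamma>-3,\qquad q=\max(\gamma,0).$$

Put $\tau=\tan(\theta/2)\in(0,1]$, and define $\beta\ge0$ by $\beta(\tau)\,d\tau=2\pi b(\cos\theta)\sin\theta\,d\theta$. We use two hypotheses, with $K\ge1$ and $0<s<1$.

* **(B1)** $\beta(\tau)\le K\tau^{-1-2s}$.
* **(B2)** $\beta(\tau)\le K\beta(\tau')$ for $0<\tau'\le\tau\le1/K$.

Both hold for the standard kernels, for which $b\approx\theta^{-2-2s}$ near $0$ and $b$ is bounded elsewhere.

Let $\langle v\rangle=(1+|v|^2)^{1/2}$, $\psi_p=\langle v\rangle^{-p}$, $\nabla=\nabla_{x,v}$, and
$$\|f\|_p=\sup_{x,v}\langle v\rangle^p|f|,\qquad \|f\|_{\alpha,p}=\sup_{x,v}\,\langle v\rangle^p\|f\|_{C^\alpha(B_1(x,v))}.$$
In these norms $C^k$ means $C^{k-1,1}$ for integers $k\geq1$, and $C^0$ means bounded. We use the same notation for functions of $v$ alone.

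A **classical solution** is a continuous $f\ge0$ on $[0,T]\times\mathbb R^6$ that satisfies (1.1) along every characteristic and has
$$\sup_{t,x}\|f(t,x,\cdot)\|_{\nu,N}<\infty\quad\text{for some }\nu>2s,\ N>5+2q+2s.$$
By Lemma 7 below, $Q(f,f)$ is then continuous, so (1.1) holds pointwise.

### Known results for large data

* Alexandre, Morimoto, Ukai, Xu and Yang [1] proved local existence and uniqueness when $e^{\rho\langle v\rangle^2}f_0\in H^4_{ul}(\mathbb R^6)$, for $s<1/2$, $\gamma>-3/2$ and $\gamma+2s<1$. They lowered the Sobolev index in [2], still for $s<1/2$.
* For soft potentials, Morimoto–Yang [3], Henderson–Snelson–Tarfulea [4] and Henderson–Wang [5] allowed polynomial decay. Together these works cover $\gamma<0$ and all $s$, for weighted $H^5$ data on the torus. For $s<1/2$, weighted $C^1$ data suffice [5].
* For $\gamma<0$, Henderson–Snelson–Tarfulea [6] constructed solutions in the whole space from weighted $L^\infty$ data. Their uniqueness theorem requires Hölder data, of any exponent, **without vacuum regions**. See [7, 8] for other low-regularity results.
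* For $\gamma\ge0$, Li–Li–Xu [9] proved local well-posedness on the torus for polynomially weighted $H^3_xL^2_v$ data whose **mass density is bounded below**.
* Golding–Henderson–Silvestre [10] proved an a priori bound on $\|f\|_m$ for all $\gamma>-3$ and large $m$. They suggested that it could be used in the Cauchy theory for hard potentials, but did not pursue this.

### Results

**Theorem 1.** Let $\gamma>-3$, $0<s<1$, $2s<\alpha<2$ and $\ell>5+q$. Assume (B1), and also (B2) if $\alpha>1$. There is $m_0=m_0(\gamma,s,\alpha,\ell)>\ell$ such that the following holds for each $m>m_0$, with $C=C(\gamma,s,K,\alpha,\ell,m)$. Let $E\ge1$ and
$$f_0\ge0,\qquad \|f_0\|_m+\|f_0\|_{\alpha,\ell}\le E.$$

(a) There is a classical solution on $[0,T]$, $T=1/(CE)$, with $\|f(t)\|_m+\|f(t)\|_{\alpha,\ell}\le CE$.

(b) It is the only classical solution with datum $f_0$. If $g_0$ satisfies the same hypotheses, then $\|f(t)-g(t)\|_\ell\le C\|f_0-g_0\|_\ell$ on $[0,T]$.

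(c) If $\|f_0\|_{k,p}<\infty$ for all $k,p$, then $\sup_{[0,T]}\|f(t)\|_{k,p}<\infty$ for all $k,p$.

For $\alpha\le1$ one can take $m_0=\ell+\alpha(q+2s)/(\alpha-2s)$.

**Theorem 2.** Let $\gamma>-3$, $\int_0^1\beta\tau^2d\tau<\infty$ and $m>5+q$. For every measurable $f_0\ge0$ with $\|f_0\|_m\le E$, there is a weak solution $f\geq0$ on $[0,1/(CE)]$ with $\|f(t)\|_m\le2E$, where $C=C(\gamma,b,m)$. If $\beta\in L^1$ and $m>5+2q$, it is unique among nonnegative weak solutions with bounded $\|\cdot\|_m$ norm.

**Theorem 3 (the exponent $2s$ is sharp).** Assume (B1) and $\beta(\tau)\ge K^{-1}\tau^{-1-2s}$ for $\tau\le1/K$. Let $0<\alpha<2s$, $m\ge\ell>5+q$ and $T,L>0$. There are nonnegative $f_0,g_0\in C_c^\infty(\mathbb R^3_v)$ with $\|f_0\|_{\alpha,m}+\|g_0\|_{\alpha,m}\le1$ for which no pair of classical solutions on $[0,T]$ satisfies
$$\sup_{[0,T]}\|f(t)-g(t)\|_\ell\le L\|f_0-g_0\|_\ell.$$

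### What is new

In dimension six, $H^4_{ul}\subset C^\alpha$ for all $\alpha<1$, and $H^5_{ul}\subset C^\alpha$ for all $\alpha<2$. So Theorem 1 covers all the data of [1], and by uniqueness gives the same solutions. It removes the three restrictions on $(\gamma,s)$, replaces Gaussian by polynomial decay, and replaces $H^4_{ul}$ by $C^{2s+\varepsilon}$.

The gains over later work are as follows.

* For hard potentials with polynomial decay, Theorem 1 needs neither the density lower bound nor the periodicity of [9]. To our knowledge this is new even for smooth data. For example, for all hard inverse power laws ($\gamma=1-4s>0$), it suffices that $f_0\geq0$ and $f_0+|\nabla f_0|\le C\langle v\rangle^{-7}$.
* For soft potentials with vacuum, it lowers the regularity in [3, 4, 5] to $C^{2s+\varepsilon}$. By Theorem 3, the exponent $2s$ cannot be lowered in Theorem 1.
* Theorem 2 extends the existence of bounded weak solutions in [6] to hard potentials. For hard spheres it gives existence and uniqueness for all data with $\|f_0\|_m<\infty$, $m>7$.

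Theorem 1 does not contain the results of [6, 9], which use lower bounds to admit rougher data. Theorem 3 does not assert non-uniqueness. We do not treat $\alpha=2s$ or global existence.

### Method

Section 2 shows that the growth at large velocities cancels in the full linearized operator $Q(f,h)+Q(h,f)$, for any $f\ge0$. This is a pointwise Povzner-type inequality. For $Q(f,f)$ itself the good sign was found in [10], and (2.8) is a version of that estimate with an explicit threshold. A related cancellation is used in $L^1$ for the homogeneous equation [11]. As in [4, 12], derivatives carry fewer weights than $f$.

For $s\ge1/2$, the differentiated equation loses derivatives. Section 3 absorbs the loss into a dissipation that may vanish, using Glaeser's inequality. This adapts the Bernstein–Oleinik method for degenerate diffusions [13]. The constants involve only a $C^{\nu}$ norm with $\nu<\alpha$. We can therefore close the $C^\alpha$ estimate by nonlinear interpolation, in the spirit of Bona and Smith [14].

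We use three standard facts about Hölder norms. They are local, so the weights cause no difficulty. For $0\le\vartheta\le1$ and integers $k\geq 1$,
$$\|f\|_{\vartheta a,\ \vartheta p+(1-\vartheta)p'}\le C\|f\|_{a,p}^\vartheta\|f\|_{p'}^{1-\vartheta},\qquad \|f\|_{k,p}\le C(\|f\|_p+\|\nabla^kf\|_p).\tag{1.2}$$
For continuous $f$, $0<\alpha<2$, $k=\lceil\alpha\rceil$ and $\delta_\xi f=f(\cdot+\xi)-f$,
$$\|f\|_{\alpha,p}\le C\Big(\|f\|_p+\sup_{0<|\xi|\le1}|\xi|^{-\alpha}\|\delta_\xi^kf\|_p\Big).\tag{1.3}$$

## 2. Pointwise estimates

In Sections 2 and 3, functions depend on $v$ only, and $t$ is a parameter rather than time. In this section we fix $\ell>5+q$ and $\nu\in[0,2]$ such that
$$\int_0^1\beta(\tau)\tau^\nu d\tau<\infty.$$
Under (B1), any $\nu\in(2s,2]$ is allowed.

Let $\Phi(r)=r^\gamma$. For $n\ge1$, let $Q_n$ be the operator with the truncated kernel
$$\Phi_n=\min(\Phi,n),\qquad\beta_n=\min(\beta,n).$$
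Truncation preserves (B1), (B2) and the inequalities
$$\Phi(r)\le r^\gamma,\qquad \lambda^{-3}\Phi(r)\le\Phi(\lambda r)\le\lambda^q\Phi(r)\quad(\lambda\ge1).\tag{2.1}$$
We often drop the index $n$. **Constants $C$ never depend on $n$.** For a truncated kernel,
$$Q(g,u)=Q^+(g,u)-a_gu,\qquad a_g=\|\beta\|_{L^1}\,g*\Phi(|\cdot|).$$

### Carleman's formulas

Let $c=\cos(\theta/2)=(1+\tau^2)^{-1/2}$, so that $c\tau=\sin(\theta/2)$. For $w\ne v$ put
$$z=v-w,\qquad y_t=v+t|z|e,$$
where $e$ is a unit vector orthogonal to $z$. Write $\operatorname{av}$ for the average over the circle of such $e$. The gain term is
$$Q^+(g,u)(v)=\int g(w)\int_0^1\beta\,c^{-3}\,\Phi\Big(\frac{|z|}c\Big)\operatorname{av}u(y_\tau)\,d\tau\,dw,\tag{2.2}$$
and also
$$Q^+(g,u)(v)=\int u(w)\int_0^1\beta\,(c\tau)^{-3}\,\Phi\Big(\frac{|z|}{c\tau}\Big)\operatorname{av}g(y_{1/\tau})\,d\tau\,dw.\tag{2.3}$$

To verify these, fix $\theta$, take $\Phi=1$, and start from the weak form $\int g(v_*)u(v)\varphi(v')$. The vector $v'-v_*$ is obtained by turning $v-v_*$ through the angle $\theta/2$, in a uniformly distributed direction, and multiplying by $c$. Likewise, $v'-v$ is obtained by turning $v_*-v$ through $(\pi-\theta)/2$ and multiplying by $c\tau$. Averaging over turns through a fixed angle is self-adjoint on $L^2(\mathbb S^2)$. Polar coordinates therefore give both formulas for a.e. $v$.

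For $g,u\in C_c$, all three expressions for the gain term are continuous in $v$. So at every $v$ they define the same measure on the pair of arguments of $g$ and $u$. The formulas thus hold at every $v$, for all $\Phi$ and all Borel $g,u\ge0$.

Put $J=c^{-3}\Phi(|z|/c)/\Phi(|z|)$. By (2.1), $1\le J\le c^{-3-q}\le1+C\tau^2$. Formula (2.2) gives
$$Q(g,u)(v)=\int g(w)\Phi(|z|)\int_0^1\beta\,\Big[J\operatorname{av}\big(u(y_\tau)-u(v)\big)+(J-1)u(v)\Big]d\tau\,dw.\tag{2.4}$$
By dominated convergence, this also holds for the untruncated kernel when $\|g\|_\ell<\infty$ and $u$ is bounded and $C^\nu$ near $v$.

### Cancellation at large velocities

**Lemma 4.** Let $p>5+q$. If $R$ is large enough, depending on $p$ and $q$, and $|v|\ge R\langle w\rangle$, then
$$\operatorname{av}\psi_p(y_t)\le(1+t^2)^{-(5+q)/2}\psi_p(v)\qquad\text{for all }t>0.$$

*Proof.* Since $e\cdot v=e\cdot w$, we have $\langle y_t\rangle^2=\langle v\rangle^2(1+t^2)(1+X)$, where
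$$X=\frac{t^2(|z|^2-\langle v\rangle^2)+2t|z|\,e\cdot w}{(1+t^2)\langle v\rangle^2}.$$
Take $R\ge10$. Then $\big||z|^2-\langle v\rangle^2\big|\le3\langle v\rangle^2/R$ and $|z||w|\le2\langle v\rangle^2/R$. Since $\operatorname{av}e=0$,
$$|X|\le\frac5R\frac t{\sqrt{1+t^2}}\le\frac12,\qquad|\operatorname{av}X|\le\frac3R\frac{t^2}{1+t^2}.$$
Taylor's formula gives
$$\operatorname{av}(1+X)^{-p/2}\le1+\frac{C_p}R\frac{t^2}{1+t^2}\le(1+t^2)^{C_p/R}.$$
Choose $R$ with $C_p/R\le(p-5-q)/2$. ∎

Fix $p\ge\ell$, and take $R\ge10$ as in Lemma 4 for both exponents $p$ and $p+q$. Given $v$, define
$$S=\{w:R\langle w\rangle\le|v|\},\qquad u^\flat=u1_S,\qquad u^\sharp=u1_{S^c},$$
$$D(f)=\int_Sf(w)\Phi(|z|)\,dw\int_0^1\beta\,(c\tau)^2d\tau.$$
The set $S$ does not meet $B_1(v)$, and $\langle v\rangle\le2R\langle w\rangle$ for $w\notin S$. Also $|D(f)|\le C\|f\|_\ell\langle v\rangle^q$.

**Lemma 5.** Let $f\ge0$ and $N\ge0$. At the point $v$:

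(i) $|Q(g,u^\sharp)|\le C\|g\|_\ell\|u\|_{\nu,N}\langle v\rangle^{q+\nu-N}$;

(ii) $Q^+(\psi_p,f^\flat)\le D(f)\psi_p$, and the same holds with $p+q$ in place of $p$;

(iii) $Q(f,\psi_p^\sharp)\le\big(-D(f)+C\|f\|_\ell\big)\psi_p$.

*Proof.* (i) The function $u^\sharp$ equals $u$ on $B_1(v)$ and is bounded everywhere by $C\|u\|_N\psi_N(v)$. If $\tau|z|<1$, use Taylor's formula, whose linear term averages to zero. Otherwise use the sup bound. In both cases,
$$|\operatorname{av}(u^\sharp(y_\tau)-u(v))|\le C\|u\|_{\nu,N}\psi_N(v)(\tau|z|)^\nu.$$
By (2.4),
$$|Q(g,u^\sharp)(v)|\le C\|u\|_{\nu,N}\psi_N(v)\int|g(w)||z|^\gamma\langle z\rangle^\nu dw.\tag{2.5}$$
The integral is at most $C\|g\|_\ell\langle v\rangle^{q+\nu}$, since $\gamma>-3$ and $\ell>5+q$.

(ii) In (2.3), the factor $(c\tau)^{-3}\Phi(|z|/(c\tau))$ is at most $(c\tau)^{-3-q}\Phi(|z|)$. Lemma 4 with $t=1/\tau$ gives $\operatorname{av}\psi_p(y_{1/\tau})\le(c\tau)^{5+q}\psi_p(v)$ for $w\in S$. Multiply these bounds and integrate.

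(iii) For $w\in S$, Lemma 4 with $t=\tau$ gives
$$J\operatorname{av}\psi_p^\sharp(y_\tau)-\psi_p(v)\le(c^2-1)\psi_p(v)=-(c\tau)^2\psi_p(v).$$
Hence $Q(f^\flat,\psi_p^\sharp)\le-D(f)\psi_p$. For $Q(f^\sharp,\psi_p^\sharp)$, use (2.5). On $S^c$ we have $\langle z\rangle\le C\langle w\rangle$, so the integral in (2.5) is at most $C\|f\|_\ell$. ∎

**Proposition 6.** Let $p\ge\ell$. For the original and the truncated kernels,
$$\|Q(g,u)\|_p\le C\|g\|_{p+q}\|u\|_{\nu,p+q+\nu}.\tag{2.6}$$
For truncated kernels, $f\ge0$, and vector-valued $h$ with $|h|\le M\psi_p$,
$$MQ^+(f,\psi_p)+|Q(h,f)|\le\big(a_f+C\|f\|_{\nu,p+q+\nu}\big)M\psi_p,\tag{2.7}$$
$$Q^+(f,f)\le\big(a_f+C\|f\|_\ell\big)\|f\|_p\,\psi_p.\tag{2.8}$$

*Proof.* At $v$ we have $Q(g,u)=Q(g,u^\sharp)+Q^+(g,u^\flat)$. By (ii),
$$|Q^+(g,u^\flat)|\le\|g\|_{p+q}D(|u|)\psi_{p+q}\le C\|g\|_{p+q}\|u\|_\ell\,\psi_p.$$
Together with (i), this proves (2.6). The same bound with $u=\psi_p$, together with (iii), gives
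$$Q^+(f,\psi_p)\le\big(a_f-D(f)+C\|f\|_{p+q}\big)\psi_p.$$
By (i) and (ii),
$$|Q(h,f)|\le|Q(h,f^\sharp)|+MQ^+(\psi_p,f^\flat)\le\big(C\|f\|_{\nu,p+q+\nu}+D(f)\big)M\psi_p.$$
The terms $D(f)$ cancel, which proves (2.7). Finally,
$$Q^+(f,f)\le\|f\|_p\big[Q^+(f,\psi_p^\sharp)+Q^+(\psi_p,f^\flat)\big],$$
so (ii) and (iii) give (2.8). ∎

**Lemma 7.** If $N>\ell+q+\nu$, there are $\varepsilon_n\to0$ such that
$$\|(Q-Q_n)(u,u)\|_\ell\le\varepsilon_n\|u\|_{\nu,N}^2.$$

*Proof.* Let $\|u\|_{\nu,N}\le1$. By (2.6) with $p=N-q-\nu>\ell$, it suffices to prove uniform convergence for bounded $v$. Put $k=\beta\Phi J$ and $k'=\beta\Phi(J-1)$, and let $k_n,k_n'$ be their truncated versions. By (2.4),
$$|(Q-Q_n)(u,u)(v)|\le C\langle v\rangle^N\iint\psi_N(z)\big(|k-k_n|(\tau|z|)^\nu+|k'-k_n'|\big)\,d\tau\,dz.$$
The integrand tends to zero pointwise. It is dominated by the integrable function $C\beta\tau^\nu|z|^\gamma\langle z\rangle^{\nu-N}$. ∎

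## 3. The term that loses derivatives

Differentiating (1.1) twice produces $Q(\partial f,\partial f)$, which involves $1+2s$ derivatives of $f$. The next lemma controls this term without a lower bound on $f$.

**Lemma 8.** Assume (B1) and (B2), and let the kernel be truncated. Let $\max(1,2s)<\nu<2$ and $p>5+q$. Choose $\eta\in(0,1)$ with $\eta>1+2s-\nu$, and set
$$\kappa=\frac{q+2}{2-2s},\qquad p'=p+q+1+\kappa,\qquad N=2p'.$$
Suppose that, for some $A>0$,
$$0\le f\le A\psi_N,\qquad|g|\le(A\psi_N)^{1/\nu}f^{1-1/\nu}.\tag{3.1}$$
Let $h$ be vector valued with $|h|\le M\psi_p$. Let $u$ be continuously differentiable, with the components of $\nabla_vu$ among those of $h$. For a constant unit vector $\omega$, put $H=M\psi_p-\omega\cdot h\ge0$. Then for every $\varepsilon>0$,
$$|Q(g,u)|\le\varepsilon\,Q^+(f,H)+C_\varepsilon A\big(M+\|u\|_{\eta,N}\big)\psi_p.$$

*Proof.* Define $\rho(w)\in[0,1]$ by $f=A\psi_N\rho^\nu$. Then $|g|\le A\psi_N\rho^{\nu-1}$, so points with $\rho(w)=0$ do not contribute to (2.4). Fix $v$ and put
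$$r=r(w)=K^{-1}\rho(w)\langle z\rangle^{-\kappa},\qquad\Theta(z)=|z|^\gamma\langle z\rangle^{-q}.$$
Then
$$r|z|\le1,\qquad\Phi|z|^2r^{2-2s}\le\Theta\rho^{2-2s},\qquad\int\psi_p(w)\Theta(z)\,dw\le C.\tag{3.2}$$

The term with $(J-1)u(v)$ in (2.4) is at most $CA\|u\|_N\langle v\rangle^{q-N}\le CA\|u\|_N\psi_p(v)$. Split the other term into $I_1$, where $\tau>r$, and $I_2$, where $\tau\le r$.

*Estimate of $I_1$.* Since
$$|y_\tau|^2=|v|^2+\tau^2|z|^2+2\tau|z|\,e\cdot w\ge|v|^2-|w|^2,$$
we have $\langle v\rangle\le\langle y_\tau\rangle\langle w\rangle$. Treating $\tau|z|<1$ and $\tau|z|\ge1$ separately, we get
$$|u(y_\tau)-u(v)|\le C\|u\|_{\eta,p'}(\tau|z|)^\eta\,\psi_{p'}(v)\langle w\rangle^{p'}.$$
By the choice of $\eta$,
$$\int_r^1\beta\tau^\eta d\tau\le r^{1-\nu}\int_0^1\beta\tau^{\eta+\nu-1}d\tau\le Cr^{1-\nu}.$$
Moreover $|g|r^{1-\nu}\le CA\psi_N(w)\langle z\rangle^\kappa$. Therefore
$$|I_1|\le CA\|u\|_{\eta,p'}\psi_{p'}(v)\int\psi_{p'}(w)\Theta(z)\langle z\rangle^{p'-p}dw\le CA\|u\|_{\eta,N}\psi_p(v).$$

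*Estimate of $I_2$.* Write $\psi=\psi_p(v)$ and $h=M\psi_p\omega+h_1$. Since $|h|\le M\psi_p$,
$$|h_1|^2=|h|^2-2M\psi_p\,\omega\cdot h+M^2\psi_p^2\le2M\psi_pH.$$
For $t\le r$ we have $|y_t-v|\le1$. Hence $\psi_p(y_t)\le C\psi$ and $|\operatorname{av}(e\,\psi_p(y_t))|\le Ct|z|\psi$. Insert the decomposition of $h$ into
$$u(y_\tau)-u(v)=|z|\int_0^\tau e\cdot\nabla_vu(y_t)\,dt.$$
With $\bar H(t)=\operatorname{av}H(y_t)$, this gives, for $\tau\le r$,
$$|\operatorname{av}(u(y_\tau)-u(v))|\le CM\psi\,\tau^2|z|^2+C|z|(M\psi)^{1/2}\int_0^\tau\bar H(t)^{1/2}dt.$$

Let $\Gamma(w)=\int_0^1\beta\bar H\,dt$. By (B2), the Cauchy–Schwarz inequality and (B1),
$$\beta(\tau)\int_0^\tau\bar H^{1/2}dt\le(K\beta(\tau))^{1/2}\int_0^\tau(\beta\bar H)^{1/2}dt\le K\tau^{-s}\,\Gamma^{1/2}.$$
Integrate over $0<\tau\le r$, using $s<1$, and apply Young's inequality:
$$\begin{aligned}|I_2|&\le C\int|g|\Phi\Big(M\psi|z|^2r^{2-2s}+|z|r^{1-s}(M\psi\Gamma)^{1/2}\Big)dw\\&\le\varepsilon\int f\Phi\Gamma\,dw+C_\varepsilon M\psi\int_{\{f>0\}}\Big(|g|+\frac{g^2}f\Big)\Phi|z|^2r^{2-2s}dw.\end{aligned}$$
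The first integral is at most $Q^+(f,H)(v)$, by (2.2) and $J\ge1$. In the second, $|g|+g^2/f\le2A\psi_N\rho^{\nu-2}$. By (3.2), its integrand is at most $2A\psi_N\Theta\rho^{\nu-2s}$. Since $\nu>2s$, the integral is at most $CA$. ∎

Hypothesis (3.1) follows from nonnegativity. Let $f\ge0$ on $\mathbb R^6$ with $\|f\|_{\nu,N}\le A$. Taylor's formula in the direction $-\nabla f$ gives
$$0\le f-\rho|\nabla f|+CA\psi_N\rho^\nu\qquad(0\le\rho\le1).$$
Where $f=0$ we have $\nabla f=0$. Elsewhere take $\rho=(f/(A\psi_N))^{1/\nu}$. This gives Glaeser's inequality
$$|\nabla f|\le C(A\psi_N)^{1/\nu}f^{1-1/\nu}.\tag{3.3}$$

## 4. The truncated equation

**Lemma 9.** Let $h$ be vector valued and absolutely continuous along characteristics, with $M(t)=\|h(t)\|_p$ bounded. Let $a(t,x,v)\ge0$ be bounded, let $G\geq0$ be integrable, and suppose
$$|(\mathcal T+a)h|\le\big(aM(t)+G(t)\big)\psi_p.$$
Then $M(t)\le M(0)+\int_0^tG$.

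*Proof.* Let $\Lambda=\sup a$. Then $|(\mathcal T+\Lambda)h|\le(\Lambda M+G)\psi_p$. Integrating along characteristics gives
$$e^{\Lambda t}M(t)\le Y(t):=M(0)+\int_0^te^{\Lambda t'}(\Lambda M+G)\,dt'.$$
Thus $(e^{-\Lambda t}Y)'\le G$, and the claim follows. ∎

### Existence and moments

Taking $f=\psi_p$ in (2.8) shows that, for $p\ge\ell$,
$$\|Q_n(g,u)\|_p\le C_{n,p}\|g\|_p\|u\|_p.\tag{4.1}$$
Let $m\ge\ell$, $f_0\ge0$ and $\|f_0\|_m<\infty$. Picard iteration along characteristics gives a unique solution of $\mathcal Tf=Q_n(f,f)$, which continues as long as $\|f\|_m$ stays bounded. It is nonnegative, because for large $\Lambda$ the short-time iteration for
$$(\mathcal T+\Lambda)f=Q_n^+(f,f)+(\Lambda-a_f)f$$
preserves nonnegativity.

By (2.8) and Lemma 9, whenever $p\geq\ell$ and $\|f_0\|_p<\infty$,
$$\|f(t)\|_p\le\|f_0\|_p+C_p\int_0^t\|f\|_\ell\|f\|_p\,dt'.\tag{4.2}$$
Taking $p=m$, we see that the solution exists, with
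$$\|f(t)\|_m\le2\|f_0\|_m,\qquad\text{for }t\le1/(C\|f_0\|_m).\tag{4.3}$$

Since $Q_n$ commutes with translations, Leibniz' rule holds in both $x$ and $v$. So for smooth data the iteration also converges in $\|\cdot\|_{k,p}$, if this norm is initially finite. The equation for $\nabla^kf$ is linear in $\nabla^kf$. By (4.1), (4.2) and induction on $k$, the norm $\|f\|_{k,p}$ stays bounded on the interval in (4.3). At this stage the bound depends on $n$ and $\|f_0\|_{k,p}$.

### Stability

**Lemma 10.** Let $N\ge\ell+q+\nu$. Suppose $f,g\ge0$ satisfy
$$\mathcal Tf=Q_n(f,f)+r_f,\qquad\mathcal Tg=Q_n(g,g)+r_g,$$
and $\|f(t,x,\cdot)\|_{\nu,N}+\|g(t,x,\cdot)\|_{\nu,N}\le A(t)$ with $A$ bounded. Then
$$\|(f-g)(t)\|_\ell\le\Big(\|(f-g)(0)\|_\ell+\int_0^t\|r_f-r_g\|_\ell\Big)\exp\Big(C\int_0^tA\Big).$$

*Proof.* With $F=(f+g)/2$ and $h=f-g$,
$$(\mathcal T+a_F)h=Q_n^+(F,h)+Q_n(h,F)+r_f-r_g.$$
By (2.7), Lemma 9 applies with $p=\ell$ and $G=CA\|h\|_\ell+\|r_f-r_g\|_\ell$. Gronwall's inequality concludes the proof. ∎

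### The differentiated equation

Let $f\geq0$ be a smooth solution of the truncated equation. For $k\ge1$ put $h=(\partial^\mu f)_{|\mu|=k}$ and $M(t)=\|h(t)\|_p$. Then
$$(\mathcal T+a_f)h=Q^+(f,h)+Q(h,f)+\mathcal Bh+\mathcal R.$$
Here $\mathcal B$ is a constant matrix, coming from $[\partial_{v_i},v\cdot\nabla_x]=\partial_{x_i}$. The components of $\mathcal R$ are linear combinations of the terms
$$Q(\partial^{\mu'}f,\partial^{\mu-\mu'}f),\qquad1\le|\mu'|\le k-1.\tag{4.4}$$

For a unit vector $\omega$, put $H=M\psi_p-\omega\cdot h$. Then $\omega\cdot Q^+(f,h)=MQ^+(f,\psi_p)-Q^+(f,H)$. So (2.7) gives
$$\omega\cdot(\mathcal T+a_f)h\le\big(a_f+C+C\|f\|_{\nu,p+q+\nu}\big)M\psi_p-Q^+(f,H)+|\mathcal R|.\tag{4.5}$$

Now suppose that (B1) and (B2) hold and $\max(1,2s)<\nu<2$. Let $\mathcal R_1$ be the part of $\mathcal R$ with $|\mu'|=1$. By (3.3), Lemma 8 applies to each of its terms at every $(t,x)$. With $\eta,N$ as in that lemma and $\varepsilon$ small depending on $k$, we obtain
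$$|\mathcal R_1|\le Q^+(f,H)+C\|f\|_{\nu,N}\big(M+\|f\|_{k-1+\eta,N}\big)\psi_p.\tag{4.6}$$

## 5. Proof of Theorem 1

### Step 1. Parameters

Let $k=\lceil\alpha\rceil\in\{1,2\}$.

If $\alpha\le1$, let $m>m_0=\ell+\alpha(q+2s)/(\alpha-2s)$. Choose $\nu\in(2s,\alpha)$ so close to $2s$ that
$$N:=\ell+(1-\nu/\alpha)(m-\ell)>\ell+q+\nu.$$

If $\alpha>1$, choose $\nu\in(\max(1,2s),\alpha)$. Take $\eta,N$ from Lemma 8 with $p=\ell$, and let
$$m>m_0=\max\Big(\frac{2N}{1-\eta},\frac{\alpha N}{\alpha-\nu}\Big).$$

In both cases $N>\ell+q+\nu$, and (1.2) gives
$$\|f\|_{\nu,N}\le C(\|f\|_{\alpha,\ell}+\|f\|_m).\tag{5.1}$$
In the second case it also gives
$$\|f\|_{1+\eta,N}\le C(\|\nabla^2f\|_\ell+\|f\|_m).\tag{5.2}$$

### Step 2. A uniform Hölder bound

Let $f_0^\varepsilon$ be the convolution of $f_0$ with an even, nonnegative mollifier supported in the ball of radius $\varepsilon\le1$ in $\mathbb R^6$. Then
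$$\|f_0^\varepsilon\|_m\le CE,\qquad\|f_0^\varepsilon-f_0\|_\ell\le CE\varepsilon^\alpha,\qquad\|\nabla^kf_0^\varepsilon\|_\ell\le CE\varepsilon^{\alpha-k}.$$

Fix $n$. For $1/n\le\varepsilon\le1$, let $f^\varepsilon$ solve $\mathcal Tf=Q_n(f,f)$ with datum $f_0^\varepsilon$. By (4.3), these solutions exist on a common interval $[0,T_0]$, $T_0=1/(CE)$, and $\|f^\varepsilon\|_m\le CE$ there. Define
$$Z(t)=E+\sup_{1/n\le\varepsilon\le1}\ \sup_{t'\le t}\|f^\varepsilon(t')\|_{\alpha,\ell},\qquad I(t)=\int_0^tZ.$$
By Section 4, $Z$ is finite on $[0,T_0]$. By (5.1), $1+\|f^\varepsilon(t)\|_{\nu,N}\le CZ(t)$.

For $\varepsilon\le\varepsilon'$, Lemma 10 gives
$$\|f^\varepsilon(t)-f^{\varepsilon'}(t)\|_\ell\le CE(\varepsilon')^\alpha e^{CI(t)}.\tag{5.3}$$

Next apply (4.5) to $f=f^\varepsilon$ with $p=\ell$. If $k=1$, then $\mathcal R=0$. If $k=2$, then $\mathcal R=\mathcal R_1$, and we use (4.6) and (5.2). Taking the supremum over $\omega$, we get in both cases
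$$|(\mathcal T+a_f)h|\le\big(a_fM+CZ(M+E)\big)\psi_\ell.$$
Lemma 9 and Gronwall's inequality give
$$\|\nabla^kf^\varepsilon(t)\|_\ell\le CE\varepsilon^{\alpha-k}e^{CI(t)}.\tag{5.4}$$

Given $0<|\xi|\le1$, put $\varepsilon'=\max(\varepsilon,|\xi|)$. Then
$$\|\delta_\xi^kf^\varepsilon\|_\ell\le C\|f^\varepsilon-f^{\varepsilon'}\|_\ell+C|\xi|^k\|\nabla^kf^{\varepsilon'}\|_\ell\le CE|\xi|^\alpha e^{CI}.$$
Here we used (5.3) and (5.4), and the fact that the first term vanishes when $|\xi|\le\varepsilon$.

By (1.3), it follows that $I'=Z\le C_1Ee^{C_1I}$, with $C_1$ independent of $n$. Thus $(e^{-C_1I})'\ge-C_1^2E$, and so
$$Z\le2C_1E\quad\text{on }[0,T],\qquad T=\min\Big(T_0,\frac1{2C_1^2E}\Big).\tag{5.5}$$

### Step 3. Existence

Let $f_n$ be the solution of Step 2 with $\varepsilon=1/n$. By (5.1) and (5.5), $\|f_n(t)\|_{\nu,N}\le CE$ on $[0,T]$.

For $n'>n$, the function $f_{n'}$ solves the equation for $Q_n$ with error $(Q_{n'}-Q_n)(f_{n'},f_{n'})$. By Lemma 7, this error tends to zero in $\|\cdot\|_\ell$ as $n\to\infty$, uniformly in $n'$ and $t$. By Lemma 10, $(f_n)$ is Cauchy in $\sup_t\|\cdot\|_\ell$. Its limit $f$ is continuous and nonnegative, and inherits the bounds in (a).

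For fixed $j$, (4.1) gives $Q_j(f_n,f_n)\to Q_j(f,f)$. With Lemma 7, this implies $Q_n(f_n,f_n)\to Q(f,f)$ uniformly. So we may pass to the limit in the equation integrated along characteristics. Since $N>5+2q+2s$, the limit is a classical solution. This proves (a).

### Step 4. Uniqueness and stability

Let $f,g$ be two classical solutions. By definition, we can choose $\tilde\nu\in(2s,2)$, $\tilde\ell>5+q$ and $\tilde N>\tilde\ell+q+\tilde\nu$ such that both have bounded velocity norm $\|\cdot\|_{\tilde\nu,\tilde N}$.

By Lemma 7, both solve the truncated equation up to errors that tend to zero in $\|\cdot\|_{\tilde\ell}$. Apply Lemma 10 with these parameters and let $n\to\infty$. If $f_0=g_0$, this gives $f=g$.

For the solutions in (a), the same argument applies with $\nu,\ell,N$ and $A\le CE$. Since $ET\le C$, it gives the Lipschitz bound in (b).

### Step 5. Smoothness

Let $f_0$ be as in (c), and now let $k\geq0$ be any integer. We show by induction on $k$ that $\|f_n(t)\|_{k,p}$ is bounded for every $p$, uniformly in $n$ and $t\le T$. Constants may now depend on $f_0$.

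The case $k=0$ follows from (4.2). By (1.2) and (5.5), $\|f_n\|_{\nu,P}$ is then bounded for every $P$.

Let $k\ge1$, $p\ge\ell$ and $M=\|\nabla^kf_n\|_p$. By (1.2) and the case $k=0$,
$$\|f_n\|_{a,P}\le C_{a,P}(1+M)\qquad\text{for all }a<k\text{ and all }P.$$
Consider a term (4.4) with $j=|\mu'|>\nu$. By (2.6) and the induction hypothesis, its $\|\cdot\|_p$ norm is at most
$$C\|f_n\|_{j,p+q}\|f_n\|_{k-j+\nu,\,p+q+\nu}\le C(1+M).$$
Since $\nu<2$ and $\nu\neq1$, the only other case is $j=1<\nu$, which is covered by (4.6). Hence (4.5) and Lemma 9 give
$$M(t)\le M(0)+C\int_0^t(1+M).$$
Gronwall's inequality completes the induction. Letting $n\to\infty$ proves (c). ∎

## 6. Proof of Theorem 2

For a test function $\varphi$, put
$$\mathcal A\varphi(v,v_*)=|v-v_*|^\gamma\int_{\mathbb S^2}b\,\big(\varphi(v')-\varphi(v)\big)\,d\sigma.$$
We have $|v'-v|=c\tau|v-v_*|$, and the azimuthal average of $v'-v$ is $-(c\tau)^2(v-v_*)$. Hence
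$$|\mathcal A\varphi|\le C\|\varphi\|_{C^2_v}|v-v_*|^{\gamma+1}\langle v-v_*\rangle.\tag{6.1}$$
For $m>5+q$, the right side is integrable against $\psi_m(v)\psi_m(v_*)$. The truncated versions $\mathcal A_n\varphi$ obey the same bound and converge to $\mathcal A\varphi$ for $v\ne v_*$.

A *weak solution* is a function $f$ such that, for all $\varphi\in C_c^\infty([0,T)\times\mathbb R^6)$,
$$\int f_0\varphi(0)\,dx\,dv+\int f\,\mathcal T\varphi\,dt\,dx\,dv+\int f(v)f(v_*)\,\mathcal A\varphi\,dt\,dx\,dv\,dv_*=0.$$

*Existence.* Use Sections 2 and 4 with $\nu=2$ and $\ell=m$. By (4.3), the truncated solutions $f_n$ with datum $f_0$ satisfy $0\le f_n\le2E\psi_m$ on $[0,1/(CE)]$. Along a subsequence, $f_n\to f$ weakly-$*$ in $L^\infty$.

By (6.1) and Sobolev embedding, $\mathcal Tf_n$ is bounded in $L^\infty_{t,x}H^{-4}_v$. We use the velocity averaging lemma [15] in the following form. If $f_n$ is bounded in $L^2_{loc}$ and $\mathcal Tf_n$ is bounded in $L^2_{loc}(dt\,dx;H_v^{-4})$, then $\int f_n\zeta\,dv$ is precompact in $L^2_{loc}(dt\,dx)$ for each $\zeta\in C_c^\infty(\mathbb R^3)$.

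It follows that $f_n(v)f_n(v_*)\to f(v)f(v_*)$ when tested against products $\phi(t,x)\zeta_1(v)\zeta_2(v_*)$. By density, $\langle v\rangle^m\langle v_*\rangle^mf_n(v)f_n(v_*)$ converges weakly-$*$ in $L^\infty$ to the same expression for $f$. Also $\psi_m(v)\psi_m(v_*)\mathcal A_n\varphi$ converges in $L^1$. So we can pass to the limit in the weak formulation.

*Uniqueness.* Let $\beta\in L^1$ and $m>5+2q$. Take $\nu=0$, $N=m$ and $5+q<\ell<m-q$. By (2.6), $Q(f,f)$ is bounded for every weak solution in the stated class. Such a solution therefore satisfies the equation along almost every characteristic. Lemmas 7, 9 and 10 hold with essential suprema, and the argument of Step 4 gives uniqueness. ∎

## 7. Proof of Theorem 3

The two-sided bound on $\beta$ implies (B2) with a larger $K$, so Theorem 1 applies to smooth data.

Fix $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1=\chi(0)$. Fix a smooth $\zeta\ge0$, compactly supported in $\Omega=\{2<|v|<3\}$, with $\|\zeta\|_\ell=1$. Choose $\alpha'\in(\alpha,2s)$. For large $\lambda$, set
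$$\varepsilon=\lambda^{-\alpha'},\qquad f_0=\varepsilon\chi(\lambda v),\qquad g_0=f_0+\frac\varepsilon{10L}\zeta.$$
Both data tend to zero in $\|\cdot\|_{\alpha,m}$ as $\lambda\to\infty$.

Suppose that classical solutions $f,g$ exist on $[0,T]$ and satisfy
$$\|f-g\|_\ell\le L\|f_0-g_0\|_\ell=\varepsilon/10.$$
By Step 4, they are independent of $x$. We derive a contradiction for large $\lambda$. The constants below do not depend on $\lambda$.

Let $F$ be the local solution with datum $\chi$. By Theorem 1(c) and (2.6), $\|F(t)-\chi\|_\ell\le Ct$. Scaling and uniqueness give
$$f(t,v)=\varepsilon F(\varepsilon\lambda^{-3-\gamma}t,\lambda v).$$
Hence $\|f(t)-f_0\|_\ell\le CT\varepsilon^2\le\varepsilon/10$, and therefore
$$\|g(t)-f_0\|_\ell\le\varepsilon/5\qquad\text{on }[0,T].\tag{7.1}$$

In particular $\|g\|_\ell\le C\varepsilon$, so (6.1) gives $|\frac d{dt}\int g\zeta\,dv|\le C\varepsilon^2$. Since $\zeta\le1$, there is $c_0>0$ such that
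$$\int_\Omega g(t,w)\,dw\ge\int g\zeta\,dv\ge c_0\varepsilon\qquad\text{on }[0,T].\tag{7.2}$$

By (7.1), $g(t,y)\le\varepsilon/5$ for $|y|\ge1/\lambda$, while $U(t):=\max g(t)\ge4\varepsilon/5$. Let $v$ be a maximum point of $g(t)$, so that $|v|\le1/\lambda$. In (2.4), all the differences $g(y_\tau)-g(v)$ are nonpositive.

If $w\in\Omega$ and $\tau\ge2/\lambda$, then $1\le|z|\le4$ and $|y_\tau|\ge1/\lambda$. For these $w$ and $\tau$, the difference is at most $-3\varepsilon/5$. Using (7.2) and the lower bound on $\beta$, we obtain
$$\partial_tg(t,v)=Q(g,g)(v)\le-c_1\varepsilon^2\int_{2/\lambda}^{1/K}\beta\,d\tau+C\varepsilon^2\le-c_2\varepsilon^2\lambda^{2s},$$
with $c_1,c_2>0$.

The function $U$ is Lipschitz, and at almost every $t$ its derivative equals $\partial_tg(t,v)$ at a maximum point. Thus
$$U(T)\le\varepsilon\big(6/5-c_2T\lambda^{2s-\alpha'}\big)<0$$
for large $\lambda$. This contradicts $g\ge0$. ∎
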